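\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\D}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\wtl}{\widetilde}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Products of nonconjugate powers in free products]
{Products of nonconjugate powers and mixed commutator factorizations in free products of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Ivanov and Klyachko, a product of high powers of conjugate hyperbolic elements in a free product of torsion free groups is not a product of few commutators and conjugates of elements of the factors. We remove the conjugacy assumption. Our bound is sharp for free products of left-orderable groups. A three times weaker bound holds, and is sharp, for free products of groups without involutions. In particular, the stable commutator length of an integral chain in a free group is either $0$ or at least $1/2$, as conjectured by Calegari.
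\end{abstract}

\maketitle

\section{Introduction}

Two classical facts about a free group are that a nontrivial commutator is not a proper power, due to Sch\"utzenberger \cite{Sch}, and that $x^py^qz^r=1$ with $p,q,r\ge2$ forces $x,y,z$ to commute, due to Lyndon and Sch\"utzenberger \cite{LSch}. Ivanov and Klyachko \cite{IK} extended the first fact as follows. Call an element of a free product $\FF= *_{\alpha\in I}\,G_\alpha$ \emph{elliptic} if it is conjugate into a free factor, and \emph{hyperbolic} otherwise. Consider an equality
\begin{equation}\label{main}
c_1\dots c_k\,d_1\dots d_\ell=h_1^{n_1}\dots h_m^{n_m}
\end{equation}
in $\FF$, where the $c_i$ are commutators, the $d_i$ are elliptic, the $h_j$ are hyperbolic, and the $n_j$ are nonzero integers. If the groups $G_\alpha$ are torsion free, all $n_j$ are positive, and \emph{all $h_j$ are conjugate}, then
$n_1+\dots+n_m\le 2k+\ell+m-2$.

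The second fact concerns powers of unrelated elements, and so does our Theorem. We call $z_1,\dots,z_r\in\FF$ \emph{independent} if they are hyperbolic, are not proper powers, and $z_i$ is not conjugate to $z_j^{\pm1}$ for $i\ne j$. Any finitely many hyperbolic elements are conjugate to powers of independent elements. So we lose nothing by assuming that each $h_j$ in \eqref{main} is conjugate to one of $z_1,\dots,z_r$. We then say that \eqref{main} is an \emph{equality over} $z_1,\dots,z_r$, and we let $\nu_i$ be the sum of those $n_j$ for which $h_j$ is conjugate to $z_i$.

Let $L$ be the set of letters of cyclically reduced words conjugate to $z_1^{\pm1},\dots,z_r^{\pm1}$, and let $3\le N\le\infty$. We say that $L$ is \emph{$N$-orderable} if there are a left-orderable group $H$ and an injective map $L\to H\setminus\{1\}$, $x\mapsto\bar x$, such that every relation $x_1\dots x_s=1$ in $\FF$ with $x_i\in L$ and $s<N$ implies $\bar x_1\dots\bar x_s=1$.

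\begin{thm}
Let $z_1,\dots,z_r$ be independent elements of a free product $\FF$ of left-orderable groups. They can be numbered so that, for every equality \eqref{main} over $z_1,\dots,z_r$ in which not all $\nu_i$ vanish, the first nonzero term $\nu$ of the sequence $\nu_1,\dots,\nu_r$ satisfies
\begin{equation}\label{b1}
|\nu|\le 2k+\ell+m-2 .
\end{equation}
For a free product of arbitrary groups, the same holds with the bound
\begin{equation}\label{b2}
\Bigl(1-\frac2N\Bigr)|\nu|\le 2k+\ell+m-2
\end{equation}
provided that $L$ is $N$-orderable. In particular, if no letter in $L$ has order $2$, then $|\nu|\le 3(2k+\ell+m-2)$.
\end{thm}

Thus one conjugacy class obeys the Ivanov--Klyachko inequality, and each power from the other classes costs no more than one elliptic factor $d_i$.

The case $r=1$ has a long history. Culler \cite{Cul} wrote $[a,b]^{2k-1}$ as a product of $k$ commutators. Duncan and Howie \cite{DH} proved that, in a free product of locally indicable groups, no higher power of a hyperbolic element is such a product. Chen \cite{C} and Ivanov and Klyachko \cite{IK} extended this to torsion free factors. Bereznyuk and Klyachko \cite{BK} proved $\nu-2\lfloor\nu/N\rfloor\le2k+\ell+m-2$ when $r=1$, all $n_j$ are positive, and all letters have order at least $N$; see also \cite{Ber}.

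What was known for $r>1$ is best stated in terms of stable commutator length. An \emph{integral chain} in a group is a formal sum $c=t_1g_1+\dots+t_sg_s$ of group elements with integer coefficients. Let $k_n\le\infty$ be the least number of commutators needed to write some product of conjugates of $g_1^{nt_1},\dots,g_s^{nt_s}$. Then $\scl(c):=\liminf_{n\to\infty} k_n/n$. Two chains are \emph{equivalent} if they agree modulo the relations $g^n=ng$ and $h^{-1}gh=g$. Equivalent chains have the same $\scl$, see \cite[Sect.~2.6]{Cal}.

Calegari conjectured that a nonzero value of $\scl$ on an integral chain in a free group is at least $1/2$, see \cite[Conjecture~2.6]{C}. The best earlier lower bound we know of is $1/8$, due to Tao \cite{Tao}. Our Theorem proves the conjecture.

\begin{cor}\label{cor1}
If an integral chain $c$ in a free group is not equivalent to $0$, then $\scl(c)\ge 1/2$.
\end{cor}

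Chen and Heuer obtained the bound $1/12$ for chains in free products of cyclic groups \cite{CH2}, and smaller uniform bounds that apply to all free products \cite{CH1}. Their results allow involutions. Without involutions we obtain the optimal constants.

\begin{cor}\label{cor2}
Let $c$ be an integral chain in a free product $\FF$ that is not equivalent to a chain of elliptic elements. Then $\scl(c)\ge1/2$ if the factors are left-orderable, and $\scl(c)\ge1/6$ if they have no elements of order $2$.
\end{cor}

Here are two further consequences. The first is a special case of Calegari's conjecture that was singled out as open in \cite[Sect.~2]{C}. The second is a statement of Lyndon--Sch\"utzenberger type with any number of powers.

\begin{cor}\label{cor3}
If elements $x,y$ of a free group do not commute, then $\scl(x^{-1}+y^{-1}+xy)=1/2$.
\end{cor}

\begin{cor}\label{cor4}
Let $h_1,\dots,h_m$ be nontrivial elements of a free group, and let $h_1^{n_1}\dots h_m^{n_m}$ be a product of $k\ge 0$ commutators, where all $n_j$ are positive and $n_j\ge 2k+m-1$. Then a positive power of some $h_i$ is conjugate to a negative power of some $h_j$.
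\end{cor}

The bounds of the Theorem are sharp. The identity
$$
a^nb^n=\prod_{j=1}^n a^{n-j}(ab)a^{j-n}
$$
gives equality in \eqref{b1}. In $\langle a\rangle_N*\langle b\rangle_N$ the set $\{a^{\pm1},b^{\pm1}\}$ is $N$-orderable, with $H$ free of rank two. There the same identity with $n=N$ has trivial left side, so it gives equality in \eqref{b2}. For $N=3$ we have $\scl(ab)=1/6$ by \cite[Theorem 2.93]{Cal}, which matches Corollary~\ref{cor2}.

One cannot bound all the $\nu_i$, as the equality $1=x^ny^n(x^ny^n)^{-1}$ shows. The arguments of \cite{Tao}, \cite{CH2} use the longest word, but that word may violate \eqref{b1}: the square of $a^2bab$ is conjugate to $(aba)^2(ba^2b)$.

We do not know whether, for arbitrary torsion free factors and $r>1$, some nonzero $\nu_i$ always satisfies \eqref{b1}. For such factors we prove this only up to the factor $3$, and our key lemma fails for some of them, see the end of Sect.~4. In particular, for $r=1$ and factors that are not left-orderable, the results of \cite{IK}, \cite{BK} are not superseded.

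Our argument constructs a circle action in which one of the $z_i$ has translation number $1$ and the others have translation number $0$. The use of orders to find a highest and a lowest position in a word goes back to Duncan and Howie \cite{DH}. It was developed in the stackings of Louder and Wilton \cite{LW} and in the relative stackings of Chen and Lodha \cite{CL}, which are built by blowing up actions on the line. Heuer \cite{Heu} used circle actions to certify the bound $1/2$ for a single element. Modifying an action of a free product outside an interval is a device that appears in Rivas \cite{Riv}. The new ingredient is an extremal argument that selects one word out of many.

Sect.~2 collects facts on diagrams, quasimorphisms, and actions on ordered sets. In Sect.~3 we select the word and build the circle action. The Theorem and its corollaries are proved in Sect.~4.

\section{Preliminaries}

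Elements of a free product are written as reduced words, whose letters are nontrivial elements of the factors. The number of letters of $w$ is $|w|$. A nonempty word $w$ is \emph{cyclically reduced} if $ww$ is reduced. Two cyclically reduced words are conjugate if and only if they are cyclic permutations of each other. Such a word is a proper power in the group if and only if it is one letter by letter. See \cite[Sect.~IV.1]{LS}.

We use diagrams in the sense of \cite{IK}. A \emph{closed diagram} $\D$ over $A*B$ is a finite cell decomposition of a closed oriented surface, possibly disconnected, with the following data. The vertices are divided into $A$-vertices and $B$-vertices, and every edge joins vertices of different types. Each corner at an $A$-vertex is labeled by an element of $A$, and each corner at a $B$-vertex by an element of $B$.

The label of a face is the product of its corner labels read counterclockwise. The label of a vertex is the product of the corner labels around it read clockwise. A vertex is \emph{regular} if its label is $1$, and $\D$ is \emph{reduced} if no corner is labeled by $1$. Let $e(\D)$ be the number of edges and $\reg(\D)$ the number of regular vertices.

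\begin{lemma}[{\cite[Lemma 1]{IK}}]\label{L1}
Let $u_1,\dots,u_m$ be cyclically reduced words in $A*B$. Suppose that a product of conjugates of $u_1,\dots,u_m$ equals a product of $k$ commutators and $\ell$ elliptic elements. Then there is a reduced closed diagram $\D$ with exactly $m$ faces, labeled by $u_1,\dots,u_m$, such that
$$
e(\D)-\reg(\D)\le 2k+\ell+m-2 .
$$
\end{lemma}

In \cite{IK} the inequality is written in the equivalent form $2-\chi(\D)+r_0\le 2k+\ell$, where $r_0$ is the number of irregular vertices.

A real function $\tau$ on a group is a \emph{homogeneous quasimorphism of defect at most $1$} if $\tau(g^n)=n\tau(g)$ and $|\tau(gh)-\tau(g)-\tau(h)|\le1$ for all $g,h$ and all $n\in\mathbb Z$. Such a function is constant on conjugacy classes. The classical example is the \emph{translation number} $\tau(g)=\lim_{n\to\infty} (tg^n-t)/n$ on the group of increasing homeomorphisms of $\mathbb R$ that commute with $t\mapsto t+1$; the limit does not depend on $t$. See \cite{Wood}, \cite[Chapter~2]{Cal}.

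\begin{lemma}\label{L2}
Let $\tau$ be a homogeneous quasimorphism of defect at most $1$ on $A*B$ that vanishes on $A\cup B$. If $u_1,\dots,u_m$ are the face labels of a reduced closed diagram $\D$, then
$$
|\tau(u_1)+\dots+\tau(u_m)|\le e(\D)-\reg(\D).
$$
\end{lemma}

\begin{proof}
We may assume that $\D$ is connected. Let it have genus $g$ and $r_0$ irregular vertices. Thicken the $1$-skeleton of $\D$ to a surface made of discs and bands, and remove a small open disc around each irregular vertex.

The resulting surface maps to $K(A,1)\vee K(B,1)$. The bands go to the base point, the corners go to loops representing their labels, and the map extends over the discs of the regular vertices and over the annuli of the irregular ones. Hence a product of conjugates of $u_1,\dots,u_m$, of $r_0$ elliptic elements, and of $g$ commutators equals $1$.

Write each commutator as the product of $x^{-1}$ and a conjugate of $x$. This gives an equality $w_1\dots w_M=1$ with $M=m+r_0+2g$ and $\sum\tau(w_i)=\sum\tau(u_j)$. We have $M\ge2$ because $u_1\ne1$. Since $\tau(w_M)=-\tau(w_1\dots w_{M-1})$, we get
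$|\sum\tau(w_i)|\le M-2=e(\D)-\reg(\D)$.
\end{proof}

From here to the end of Sect.~3, $A$ and $B$ are nontrivial countable left-orderable groups and $G=A*B$. All actions are on the right and preserve the order. Recall that a left-orderable group also has a right-invariant order.

Let $X\in\{A,B\}$. An \emph{$X$-line} is a nonempty countable linearly ordered set without endpoints, with a free action of $X$, in which every interval $(y,y')$, $y<y'$, meets infinitely many orbits. For example, if $X$ acts freely on a nonempty countable ordered set $\Sigma$, such as $\Sigma=X$, then $\Sigma\times\mathbb Q$ with the lexicographic order is an $X$-line. Reversing the order of an $X$-line, or placing one $X$-line above another, gives an $X$-line. In particular, for every $x\in X\setminus\{1\}$ there is an $X$-line with a point $y$ such that $yx>y$.

Let $\Om_A$ be an $A$-line and $\Om_B$ a $B$-line. A \emph{matching} is a set $M\subset\Om_A\times\Om_B$ that is the graph of an increasing bijection between a subset of $\Om_A$ and a subset of $\Om_B$. Let $\Gamma(M)$ be the bipartite graph whose vertices are the $A$-orbits in $\Om_A$ and the $B$-orbits in $\Om_B$, with one edge from $yA$ to $y'B$ for each pair $(y,y')\in M$.

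A matching is \emph{complete} if all points are matched. In this case we identify matched points and obtain an ordered set $\Om$ with an action of $G$, which we call a \emph{$G$-line}. Its points are the edges of the graph $\Gamma(\Om):=\Gamma(M)$.

The \emph{trajectory} of $y\in\Om$ under a reduced word $w=x_1\dots x_n$ is the sequence $y,\ yx_1,\ yx_1x_2,\ \dots,\ yw$. Its terms other than the first and the last are its \emph{inner points}. Each factor acts simply transitively on the edges at a vertex of its type. So the trajectories of $y$ correspond bijectively to the paths without backtracking from the midpoint of the edge $y$ to midpoints of edges. This identifies the stabilizer of $y$ with the fundamental group of $\Gamma(\Om)$ based at the midpoint of $y$. In particular, $G$ acts freely if and only if $\Gamma(\Om)$ is a forest.

\begin{lemma}\label{L3}
Every finite matching $M$ extends to a complete matching $M^*$ such that every cycle of $\Gamma(M^*)$ lies in $\Gamma(M)$.
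\end{lemma}

\begin{proof}
Enumerate the points of both lines and match them one at a time, as in Cantor's back-and-forth argument. The possible partners of the next unmatched point form an interval, which meets infinitely many orbits. Choose a partner whose orbit contains no point matched so far. The new edge ends at a previously isolated vertex, so it creates no cycle.
\end{proof}

Taking $M=\varnothing$, we see that $G$ acts freely on an ordered set, and so has a right-invariant order.

\section{Windows}

A \emph{window} is a triple $(\Om,p,q)$, where $\Om$ is a $G$-line and $p<q$ are points of $\Om$, called the \emph{ends} of the window. With respect to a window, a nonempty reduced word $w$ is
\begin{itemize}
\item \emph{confined} if some trajectory under $w$ lies in $[p,q]$;
\item \emph{high} if $pw>q$;
\item an \emph{ascent} if $w$ is high and no proper subword of $w$ is high.
\end{itemize}
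A high word contains an ascent, and neither it nor its inverse is confined.

Let $z$ be a cyclically reduced word. By a subword of $z^\infty$ we mean a subword of a positive power of $z$, and by a subword of $z^{-\infty}$ a subword of a negative power. We call $z$ \emph{two-way} if both $z^\infty$ and $z^{-\infty}$ have high subwords.

\begin{lemma}\label{L4}
The following hold for every window.
\begin{enumerate}
\item[(a)] If neither $w$ nor $w^{-1}$ has a high subword, then $w$ is confined.
\item[(b)] If $u$ is an ascent and $qu^{-1}\le y\le p$, then the inner points of the trajectory of $y$ under $u$ lie in $[p,q]$. If $qu^{-1}<y<p$, they lie in $(p,q)$.
\item[(c)] If $z$ is two-way, then every ascent in $z^{\infty}$ or $z^{-\infty}$ is shorter than $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w=x_1\dots x_n$. The hypothesis says that the intervals $[p,q](x_1\dots x_i)^{-1}$, $0\le i\le n$, intersect pairwise. Hence they have a common point.

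(b) Let $u=u'u''$ with $u',u''$ nonempty. Neither part is high, so $yu'\le pu'\le q$ and $yu'\ge q(u'')^{-1}\ge p$. Strict inequalities for $y$ give strict inequalities for $yu'$.

(c) Let $u$ be an ascent. By (b), applied to $y=p$ and $y=qu^{-1}$, every proper subword of $u$ is confined. If $u=u's$ with $s$ nonempty, then $qs\ge pu's>q$. If $u=su''$ with $s$ nonempty, then $ps>q(u'')^{-1}\ge p$.

Let $v$ also be an ascent, and suppose that occurrences of $u$ and $v^{-1}$ in a reduced word have a nonempty common part $s$. Neither word is confined, so neither is a proper subword of the other. Hence $s$ and $s^{-1}$ are suffixes of $u$ and $v$, respectively, or they are prefixes of $u$ and $v$. In the first case $qs>q$ and $qs^{-1}>q$. In the second case $ps>p$ and $ps^{-1}>p$. Both are impossible.

Now let $z$ be two-way. The inverse of some ascent occurs in $z^\infty$, and its occurrences repeat with period $|z|$. An ascent in $z^\infty$ avoids all of them, so it is shorter than $z$. The same applies to $z^{-1}$.
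\end{proof}

The next lemma is the main step.

\begin{lemma}\label{L5}
Let $z_1,\dots,z_r$, $r\ge 1$, be independent cyclically reduced words in $G$. There is a window for which exactly one $z_i$ is two-way, and a cyclic permutation of this $z_i$ is, letter by letter, $uv^{-1}$ for some ascents $u$ and $v$.
\end{lemma}

\begin{proof}
Call a window \emph{admissible} if some $z_i$ is two-way. Admissible windows exist. Indeed, let $x_1,x_2$ be the first two letters of $z_1$, and choose right-invariant orders on $A$ and $B$ with $x_1>1$ and $x_2^{-1}>1$. Match the points $p=(1,0)$ and $q=(1,1)$ of $A\times\mathbb Q$ with the points $(1,0)$ and $(1,1)$ of $B\times\mathbb Q$, and apply Lemma~\ref{L3}. Then $x_1$ and $x_2^{-1}$ are high.

Let $W$ be the finite set of subwords of $z_1^{\pm\infty},\dots,z_r^{\pm\infty}$ of length at most $\max|z_i|$. Choose an admissible window $(\Om,p,q)$ for which \emph{the number of confined words in $W$ is maximal}.

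We may assume that $G$ acts freely on $\Om$. To arrange this, fix a right-invariant order on $G$. Let $g_-$ and $g_+$ be the least and the greatest prefix of a word in $W$, the empty prefix included. Replace $\Om$ by $\Om\times G\times\mathbb Q$, with the lexicographic order and the action $(y,g,t)w=(yw,gw,t)$. Replace $p,q$ by $(p,g_-,0)$, $(q,g_+,0)$. High words stay high. If the trajectory of $y$ under $w\in W$ lies between the old ends, then that of $(y,1,0)$ lies between the new ones. So the new window is again admissible and maximal. We call it the \emph{original} window.

Fix a finite set $Y\subset[p,q]$ that contains $p$, $q$, and a trajectory of every confined word in $W$. We will compare the original window with windows obtained by the following \emph{surgery}. Take two copies $\Om_A,\Om_B$ of $\Om$, regarded as an $A$-line and a $B$-line, and possibly place further lines above or below them. Choose a finite matching that contains $(y,y)$ for all $y\in Y$. Take its least and greatest pairs as the new ends, and complete it by Lemma~\ref{L3}.

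A trajectory survives a surgery if its inner points are matched as before. Here its first point is taken in the line of the factor containing the first letter, and its last point in the line of the factor containing the last letter. In particular, the confined words of $W$ stay confined. By maximality we have the following.

\begin{enumerate}
\item[(S)] If a surgery turns an original ascent belonging to $W$ into a confined word, then the new window is not admissible.
\end{enumerate}

\smallskip
\emph{Step 1: $W$ contains two ascents that begin in different factors or two ascents that end in different factors.}

Suppose that all ascents in $W$ begin with a letter of the factor $X_1$ and end with a letter of the factor $X_2$. Let $X_i'$ be the factor other than $X_i$. Take a two-way word $z=z_i^{\pm1}$, an ascent $u$ in $z^\infty$, and an ascent $v$ in $z^{-\infty}$. Both lie in $W$ by Lemma~\ref{L4}(c). Choose $p'$ with $\max(qu^{-1},qv^{-1})<p'<p$. Replacing $z$ by $z^{-1}$ and interchanging $u,v$ if necessary, we may assume that $p'v\le p'u$. Put $q':=p'v$, so that $q'>q$.

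Let $x\in X_1'$ be the letter preceding an occurrence of $u$ in $z^\infty$, and let $x'\in X_2'$ be the letter following an occurrence of $v$ in $z^{-\infty}$. Below $\Om_{X_1'}$ place an $X_1'$-line with a point $p''$ such that $p''x>p''$. Above $\Om_{X_2'}$ place an $X_2'$-line with a point $q''$ such that $q''x'>q''$.

Match with themselves the points of $Y$ and the inner points of the trajectories of $p'$ under $u$ and $v$. All these points lie in $[p,q]$ by Lemma~\ref{L4}(b). Also match $p'\in\Om_{X_1}$ with $p''$, and $q'\in\Om_{X_2}$ with $q''$. This surgery gives a window with ends $p',q'$ in which
$$
p'v=q',\qquad p'xu>p'u\ge q',\qquad p'vx'=q'x'>q' .
$$
So $v$ is now confined, while $xu$ and $vx'$ are high and $z$ is still two-way. This contradicts (S).

\smallskip
\emph{Step 2: an auxiliary window.}

Reversing the order of $\Om$ and interchanging $p$ and $q$ replaces the ascents by their inverses. It does not change the confined words or the two-way words. So by Step~1 we may assume that $W$ contains ascents ending in $A$ and ascents ending in $B$.

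Among the former choose $u$ with $pu$ least, and among the latter choose $v$ with $pv$ least. Add to $Y$ the inner points of the trajectories of $p$ under all ascents in $W$; they lie in $[p,q]$ by Lemma~\ref{L4}(b). Perform the surgery with the matching
$$
\{(y,y): y\in Y\}\cup\{q_0\},\qquad q_0:=(pu,\,pv)\in\Om_A\times\Om_B .
$$
We call the result $(\Om_0,p,q_0)$ the \emph{auxiliary} window. In $\Om_0$ we have $pu=pv=q_0$ and, by the choice of $u$ and $v$,
\begin{equation}\label{e1}
ps\ge q_0\quad\text{for every original ascent } s\in W .
\end{equation}

The edges $(y,y)$, $y\in Y$, belong to the forest $\Gamma(\Om)$. Hence, by Lemma~\ref{L3}, deleting the edge $q_0$ from $\Gamma(\Om_0)$ leaves a forest. The word $uv^{-1}$ is reduced, and the trajectory of $p$ under it is a loop that passes through the edge $q_0$ exactly once. This loop therefore generates the fundamental group, that is,
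\begin{equation}\label{e2}
\text{the stabilizer of } p\in\Om_0 \text{ is } \langle uv^{-1}\rangle .
\end{equation}

\smallskip
\emph{Step 3: if $z=z_i^{\pm1}$ is two-way for the original window, then no subword of $z^\infty$ is high for the auxiliary window.}

Otherwise $z^\infty$ contains an ascent $w$ of the auxiliary window. Choose $y_0\in\Om_0$ with $q_0w^{-1}<y_0<p$. Let $M$ consist of the pairs $(y,y)$, $y\in Y$, and of the inner points of the trajectory of $y_0$ under $w$ in $\Om_0$, viewed as pairs in $\Om_A\times\Om_B$. By Lemma~\ref{L4}(b), all pairs of $M$ lie in $[p,q_0)$.

The word $z^{-\infty}$ contains an original ascent $s$, and $s\in W$ by Lemma~\ref{L4}(c). Suppose that $s$ ends in $B$; the other case is symmetric, with $A,u$ and $B,v$ interchanged. Choose $t\in\Om_B$ with $t<pv$ that exceeds the second coordinates of all pairs of $M$. Perform the surgery with the matching $M\cup\{q_1\}$, where $q_1:=(pu,t)$. The new ends are $p$ and $q_1$.

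In this window $pu=q_1$, so $u$ is confined. The word $s$ is high, since $ps\ge pv>t$ in $\Om_B$. The trajectory of $y_0$ under $w$ survives. It starts below $p$, and it ends above $q_1$ because neither coordinate of $q_1$ exceeds the corresponding coordinate of $q_0$. So $w$ is high as well, and $z$ is two-way. This contradicts (S).

\smallskip
\emph{Step 4: conclusion.}

Let $z_i$ be two-way for the original window, and let $s\in W$ be an original ascent in $z_i^\infty$. Since $|s|<|z_i|$, some cyclic permutation $z'$ of $z_i$ begins with $s$. By Step~3, applied to $z_i$ and $z_i^{-1}$, and by Lemma~\ref{L4}(a), the word $z's$ is confined for the auxiliary window. Thus there is $y\in\Om_0$ with
$$
y,\ ys,\ yz',\ yz's\in[p,q_0].
$$
By \eqref{e1}, the word $s$ takes every point greater than $p$ above $q_0$. Hence $y=p$ and $yz'=p$. By \eqref{e2}, $z'$ is a power of $uv^{-1}$. As $z'$ is not a proper power, it equals $uv^{-1}$ or $vu^{-1}$. These words are reduced, so the equality holds letter by letter.

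The words $u,v$ do not depend on $i$. By independence, only one $z_i$ is two-way for the original window.
\end{proof}

We now glue a line to its mirror image to form a circle.

\begin{lemma}\label{L6}
Let $z_1,\dots,z_r$, $r\ge1$, be independent cyclically reduced words in $G$. There are an index $i$ and a homogeneous quasimorphism $\tau$ of defect at most $1$ on $G$ such that $\tau$ vanishes on $A\cup B$, $\tau(z_i)=1$, and $\tau(z_j)=0$ for $j\ne i$.
\end{lemma}

\begin{proof}
Take $(\Om,p,q)$, $z_i$, $u$, $v$ from Lemma~\ref{L5}. Order $\wtl\Om:=\Om\times\mathbb Z$ by the second coordinate first. Within $\Om\times\{n\}$, use the order of $\Om$ if $n$ is even and the reverse order if $n$ is odd. The \emph{standard action} $(y,n)g=(yg,n)$ preserves this order and commutes with the shift $\sigma(y,n)=(y,n+2)$.

Put $J_n:=[p,q]\times\{n\}$, and let $K_n$ be the set of points strictly between $J_n$ and $J_{n+1}$. Each $K_n$ is countable, dense, and without endpoints, so its order automorphisms act on it transitively. Choose $y_1\in(qu^{-1},p)$ and $y_2\in(qv^{-1},p)$. Then
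$$
(y_1u,0),\ (y_2v,1)\in K_0,\qquad (y_2,1),\ (y_1,2)\in K_1 .
$$

Take two copies $\wtl\Om_A$, $\wtl\Om_B$ of $\wtl\Om$ with the standard actions of $A$ and $B$. Choose a $\sigma$-invariant complete matching that matches
\begin{itemize}
\item every point of every $J_n$ with itself;
\item the point $(y_1u,0)$, in the copy for the factor containing the last letter of $u$, with the point $(y_2v,1)$ of the other copy;
\item the point $(y_2,1)$, in the copy for the factor containing the first letter of $v$, with the point $(y_1,2)$ of the other copy.
\end{itemize}
This is possible because only one pair is prescribed in each of $K_0$ and $K_1$.

We obtain a new action of $G$ that commutes with $\sigma$. The Dedekind completion of the underlying ordered set is isomorphic to $\mathbb R$. The orbits of $\sigma$ are unbounded in both directions, so we may choose the isomorphism so that $\sigma$ becomes $t\mapsto t+1$. Let $\tau$ be the translation number of the new action. Each factor preserves the bounded set $\Om\times\{0\}$ in its own copy, so $\tau$ vanishes on $A\cup B$.

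Since $uv^{-1}$ is cyclically reduced, the last letters of $u,v$ lie in different factors, and so do their first letters. By Lemma~\ref{L4}(b), the word $u$ carries $(y_1,0)$ through $J_0$ to $(y_1u,0)$, which is matched with $(y_2v,1)$. Then $v^{-1}$ carries this point through $J_1$ to $(y_2,1)$, which is matched with $(y_1,2)$. So $uv^{-1}$ takes a point to its image under $\sigma$, and $\tau(z_i)=1$.

It remains to show that a cyclically reduced word $z$ with $\tau(z)\ne0$ is two-way for $(\Om,p,q)$. We may assume that $\tau(z)>0$. Then the trajectory of a point below $J_0$ under a large power of $z$ ends above $J_1$. For each $n\in\{0,1\}$, some part of this trajectory starts below $J_n$, ends above $J_n$, and has all its inner points in $J_n$. Let $w_n$ be the corresponding subword of $z^\infty$.

The matching is the identity on $J_n$. Hence $w_n$ also takes a point below $J_n$ to a point above $J_n$ in the standard action. That action preserves the second coordinate, so both points lie in $\Om\times\{n\}$. For $n=0$ we get $y<p$ with $yw_0>q$, so $w_0$ is high. For $n=1$ we get $y>q$ with $yw_1<p$, so $w_1^{-1}$ is high. Thus $z$ is two-way.
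\end{proof}

\section{Proof of Theorem}

It suffices to prove \eqref{b2}. Indeed, if the groups $G_\alpha$ are left-orderable, then so is their direct sum $H$, and the natural homomorphism $\FF\to H$ shows that $L$ is $\infty$-orderable. If $L$ has no element of order $2$, then $L$ is $3$-orderable: take for $H$ the free group with one generator for each pair $\{x,x^{-1}\}\subset L$.

We first pass to two factors, as in \cite{IK}. Let $A:=\FF$, and let $B$ be the free group on letters $b_\alpha$, $\alpha\in I$. Define a homomorphism $\mu:\FF\to A*B$ by $\mu(g)=b_\alpha^{-1}gb_\alpha$ for $g\in G_\alpha$. It takes elliptic elements to elliptic elements. If $z_i$ is conjugate to the cyclically reduced word $g_1\dots g_s$, where $g_t\in G_{\alpha_t}$, then $\mu(z_i)$ is conjugate to the cyclically reduced word
$$
z_i':=g_1\,(b_{\alpha_1}b_{\alpha_2}^{-1})\,g_2\,(b_{\alpha_2}b_{\alpha_3}^{-1})\dots g_s\,(b_{\alpha_s}b_{\alpha_1}^{-1}).
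$$
Deleting the $B$-letters recovers $g_1\dots g_s$. Hence $z_1',\dots,z_r'$ are independent.

Let $\bar A$ be the subgroup of $H$ generated by the elements $\bar x$, $x\in L$. Let $\bar B$ be the subgroup of $B$ generated by the $B$-letters of the words $z_i'$. Both groups are nontrivial, countable, and left-orderable. Replace every $A$-letter $x$ of $z_i'$ by $\bar x$ to obtain a cyclically reduced word $\bar z_i$ in $\bar A*\bar B$. The map $x\mapsto\bar x$ is injective, and it commutes with inversion because $N\ge3$. So $\bar z_1,\dots,\bar z_r$ are independent.

Apply Lemma~\ref{L6} to these words, give the selected word the number $1$, and repeat with the remaining words. This produces a numbering and homogeneous quasimorphisms $\tau_1,\dots,\tau_r$ of defect at most $1$ on $\bar A*\bar B$, all vanishing on the factors, such that
$$
\tau_i(\bar z_i)=1,\qquad \tau_i(\bar z_j)=0\quad\text{for } j>i .
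$$

Now consider an equality \eqref{main} over $z_1,\dots,z_r$, and let $\nu=\nu_i$ be the first nonzero term of $\nu_1,\dots,\nu_r$. Put $\delta:=2k+\ell+m-2$. Applying $\mu$ and Lemma~\ref{L1}, we get a reduced closed diagram $\D$ over $A*B$ with $e(\D)-\reg(\D)\le\delta$. Its $j$th face is labeled by $(z_t')^{n_j}$, where $h_j$ is conjugate to $z_t$.

Let $\beta$ be the number of regular vertices of degree at least $N$, so that $\beta=0$ if $N=\infty$. Since $\D$ is reduced, every regular vertex has degree at least $2$. For finite $N$ this gives
\begin{equation}\label{e3}
\delta\ge e(\D)-\reg(\D)\ge\sum_{o\text{ regular}}\Bigl(\frac{\deg o}2-1\Bigr)\ge\frac{N-2}{2}\,\beta .
\end{equation}

Replace each corner label $x$ at an $A$-vertex by $\bar x$. The result is a reduced closed diagram $\bar\D$ over $\bar A*\bar B$. Regular vertices of degree less than $N$ stay regular, so $\reg(\bar\D)\ge\reg(\D)-\beta$. The sum of the values of $\tau_i$ on the face labels of $\bar\D$ is $\sum_t\nu_t\tau_i(\bar z_t)=\nu$. By Lemma~\ref{L2},
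$$
|\nu|\le e(\bar\D)-\reg(\bar\D)\le\delta+\beta .
$$
For $N=\infty$ this is \eqref{b2}. For finite $N$, inequality \eqref{e3} gives $|\nu|\le\delta+2\delta/(N-2)=N\delta/(N-2)$, which is again \eqref{b2}. The Theorem is proved. \qed

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
A chain as in Corollary~\ref{cor2} is equivalent to the sum of $t_1z_1+\dots+t_rz_r$ and $\ell\ge0$ elliptic elements, where $r\ge1$, the $z_i$ are independent, and all $t_i\ne0$. For this chain, a finite value of $k_n$ gives an equality \eqref{main} with $k=k_n$, $m=r$, and $\nu_i=nt_i$. By the Theorem,
$$
(1-2/N)\,n\le 2k_n+\ell+r-2,
$$
where $N=\infty$ or $N=3$, respectively. Letting $n\to\infty$ proves Corollary~\ref{cor2}.

A free group is a free product of infinite cyclic groups. A chain of elliptic elements in it is equivalent to a linear combination of basis elements. Such a combination is either $0$ or has nonzero image in the abelianization, and in the latter case $\scl=\infty$. This proves Corollary~\ref{cor1}.
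\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
The chain bounds a pair of pants, so its $\scl$ is at most $1/2$, see \cite[Sect.~2.6]{Cal}. By Corollary~\ref{cor1}, it remains to show that it is not equivalent to $0$.

If it were, then after a conjugation we would have $x=z^i$ and $y=tz^jt^{-1}$, with $xy$ conjugate to $z^{i+j}$ and $i,j\ne0$. We may assume that the free group has finite rank. Embed it in $\mathrm{SL}_2(\mathbb R)$ as a Schottky group so that $z=\mathrm{diag}(\lambda,\lambda^{-1})$ with $|\lambda|\ne1$. Then
$$
0=\tr(xy)-\tr(z^{i+j})=t_{12}t_{21}(\lambda^i-\lambda^{-i})(\lambda^j-\lambda^{-j}).
$$
So the matrix $t$ is triangular. The free group $\langle z,t\rangle$ is then solvable, hence cyclic, and $x,y$ commute. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
Suppose that the conclusion fails, and regard the free group as a free product of infinite cyclic groups. Abelianization shows that not all $h_j$ are elliptic. Move the elliptic powers to the other side, conjugating the remaining factors as needed, and write each hyperbolic $h_j$ as a power of its root. We obtain an equality \eqref{main} over independent elements in which the total number of elliptic and hyperbolic factors is $m$. The exponents belonging to one class all have the same sign. Hence $|\nu|\ge\min n_j\ge2k+m-1$, contrary to the Theorem.
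\end{proof}

Finally, we show that Lemma~\ref{L6} is false for general torsion free factors. Promislow \cite{Pro} found a torsion free group $A$ with a nonempty finite subset $P$ such that every element $x$ of $X=PP$ has two different factorizations $x=y_1y_1'=y_2y_2'$ with factors in $P$. For $g=y_2y_1^{-1}\ne1$, both $gx$ and $g^{-1}x$ lie in $X$; compare Bowditch \cite{Bow}. A right translation of $X$ preserves this last property, so we may assume that $1\notin X$.

The words $xb$, $x\in X$, are independent in $A*\langle b\rangle_\infty$. We have $(xb)^2=(xbg)(g^{-1}xb)$, and $xbg$ is conjugate to $gxb$. Every homogeneous quasimorphism $\tau$ of defect at most $1$ therefore satisfies
$$
2\tau(xb)\le\tau(gxb)+\tau(g^{-1}xb)+1 .
$$
So $\tau$ cannot equal $1$ on one of these words and $0$ on all the others.

\end{document}
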